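\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[a4paper,textwidth=15cm,textheight=25cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{qst*}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\IET}{\mathrm{IET}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{^{-1}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}

\title{Free groups of interval exchange transformations are discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

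\begin{abstract}
We prove that almost every irreducible interval exchange transformation belongs to no non-abelian free subgroup of $\IET$. The exceptional set has positive Hausdorff codimension, and so does the set of pairs generating a free group, for arbitrary permutations. This comes from two facts that need no genericity. Every finitely generated non-abelian free subgroup of $\IET$ is discrete for convergence in measure, and if it is minimal, then each of its non-trivial elements moves at least half of the interval.

We also show that a free family has at most $2^d$ members if each has at most $d$ discontinuities, that a Diophantine condition excludes free subgroups, and that a generic finitely generated subgroup of $\IET$ is amenable.
\end{abstract}

Take two interval exchange transformations, that is, two right-continuous bijections of $[0,1)$ made of finitely many translations. Must they satisfy a relation? Write $\IET$ for the group of all such maps, and let \emph{free group} always mean non-abelian free group. We are asking the following.

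\begin{qst*}[Katok]
Is there a free subgroup in $\IET$?
\end{qst*}

The transformations that exchange $n$ intervals according to a permutation $\sigma$ form a simplex $\IET_\sigma$ of dimension $n-1$. Dahmani, Fujiwara and Guirardel \cite[Theorem 5.2]{DFG1} found a dense open subset of $\IET_\sigma\times\IET_\tau$ containing no free pair, when $\tau$ is admissible. Gou\"ezel \cite{Gou} recently obtained an open subset of full Lebesgue measure, for all $\sigma$ and $\tau$. His proof uses a Diophantine condition that involves both maps. Our first result puts no condition on the second map, and it replaces measure by dimension.

\begin{thm*}[Theorem \ref{thm_single} and Corollary \ref{cor_pairs}]
Let $\sigma$ be an irreducible permutation of $n\geq2$ letters. The set of $T\in\IET_\sigma$ that belong to some free subgroup of $\IET$ has Hausdorff dimension less than $n-1$.

For arbitrary permutations $\sigma,\tau$, the pairs generating a free group lie in a closed subset of $\IET_\sigma\times\IET_\tau$ of positive Hausdorff codimension.
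\end{thm*}

Thus almost every irreducible $T$ satisfies a relation with \emph{every} $S\in\IET$. This was known for rotations and multi-rotations \cite[Theorem 3.6]{DFG1}, \cite{Nov}.

The reason is a constraint on all free subgroups, in the spirit of the Zassenhaus lemma. A group is \emph{minimal} if all its orbits are dense. Every finitely generated free subgroup of $\IET$ acts faithfully and minimally on some finite union of intervals.

\begin{thm*}[Theorems \ref{thm_half} and \ref{thm_discrete}]
Let $F<\IET$ be a finitely generated free group. Then $F$ is discrete for the topology of convergence in measure. If $F$ is minimal, then the support of every non-trivial element of $F$ has measure at least $1/2$.
\end{thm*}

In particular, no non-trivial rigid transformation lies in a free group. By comparison, the criterion of \cite[\S2]{Gou} asks that one map be uniquely ergodic and rigid by translations, and that the pair be Diophantine.

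With more generators, we need no genericity at all. Let $d(s)$ be the number of discontinuity points of $s$.

\begin{thm*}[Theorem \ref{thm_kraft}]
If $s_1,\dots,s_k\in\IET$ are a basis of a free group, then $\sum_i2^{-d(s_i)}\leq1$.
\end{thm*}

Finally, a group that is not free may still contain a free group. Juschenko, Matte Bon, Monod and de la Salle \cite{JMMS} excluded this, by proving amenability, when the translation lengths have rational rank at most $2$ in $\bbR/\bbZ$. The following holds in any rank. Here $\|\cdot\|$ is the distance to $\bbZ$.

\begin{thm*}[Theorems \ref{thm_dioph} and \ref{thm_amenable}]
Let $G<\IET$ be generated by finitely many maps, with discontinuity points $\alpha_1,\dots,\alpha_r$. If $\liminf_{q\to\infty}\sqrt q\,\max_i\|q\alpha_i\|=0$, then $G$ has no free subgroup.

For any permutations $\sigma_1,\dots,\sigma_k$, the tuples that generate an amenable group form a comeagre subset of $\IET_{\sigma_1}\times\dots\times\IET_{\sigma_k}$.
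\end{thm*}

We do not answer Katok's question. Every free subgroup of $\IET$ has non-trivial elements that fix an interval, so a negative answer amounts to replacing $1/2$ by $1$ in the second theorem. Our argument stops at $1/2$.

\medskip

The use of commutators to produce small supports comes from \cite{DFG1}. We take from \cite{Gou} the idea of iterating commutators with conjugates of one fixed element, so that supports shrink exponentially while lengths only double (it is credited there to ChatGPT). The Diophantine condition is used in \cite{Gou} to bound the measure of a non-empty support from below. Instead of measuring the support, we count its points in a ball of the orbits of the discontinuities. This count is an integer, so polynomial growth of orbits is enough to conclude. We also show that a minimal free group is automatically uniquely ergodic. The passage from one map to pairs, through the product of the two maps, follows \cite{Gou} as well.

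Here is the plan. Section \ref{sec_prelim} collects standard facts. Section \ref{sec_ue} proves unique ergodicity, and Section \ref{sec_discrete} proves discreteness. The three remaining sections are applications, independent of each other. Section \ref{sec_dim} bounds the dimension of the exceptional sets, Section \ref{sec_kraft} treats families with few discontinuities, and Section \ref{sec_nofree} treats groups with no free subgroup.

\section{Preliminaries}\label{sec_prelim}

\subsection{Interval exchange transformations}

A \emph{subdomain} of $[0,1)$ is a finite union of intervals $[a,b)$. We write $|A|$ for the Lebesgue measure of $A$. The \emph{support} $\supp g=\{x\mid gx\neq x\}$ of $g\in\IET$ is a subdomain. If a group preserves a subdomain $Y$, we put the intervals of $Y$ end to end and rescale, and so view the restriction to $Y$ as a subgroup of $\IET$.

A sequence $g_n$ tends to $\id$ \emph{in measure} if $|g_nA\,\triangle\,A|\to0$ for all measurable $A$. Equivalently, $|\{x\mid |g_nx-x|>\eps\}|\to0$ for all $\eps>0$. This is convergence for the usual weak topology on measure preserving transformations, which is a metrizable group topology. A map $T$ is \emph{rigid} if $T^{q_n}\to\id$ for some $q_n\to\infty$.

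Let $\sigma$ be a permutation of $\{1,\dots,n\}$, and let $\Delta=\{\lambda\in\bbR_{>0}^n\mid\sum\lambda_i=1\}$. For $\lambda\in\Delta$, cut $[0,1)$ into consecutive intervals of lengths $\lambda_1,\dots,\lambda_n$, and translate the $i$-th one by
\begin{equation}\label{eq_transl}
\sum_{\sigma(j)<\sigma(i)}\lambda_j-\sum_{j<i}\lambda_j .
\end{equation}
This defines $T_\lambda\in\IET_\sigma$ and identifies $\IET_\sigma$ with $\Delta$. We allow $\sigma(i+1)=\sigma(i)+1$, so we call the $n-1$ cuts \emph{break points}. The permutation $\sigma$ is \emph{irreducible} if it preserves no set $\{1,\dots,j\}$ with $0<j<n$.

\begin{lem}\label{lem_signs}
Parametrize $\IET_{\sigma_1}\times\dots\times\IET_{\sigma_k}$ by the tuple $\alpha\in\bbR^r$ of all break points. For each word $w$ in $k$ letters, there are finitely many affine forms with integer coefficients whose signs ($+$, $0$ or $-$) at $\alpha$ determine whether $w$ evaluates to $\id$.
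\end{lem}

\begin{proof}
Compose the letters one at a time. By \eqref{eq_transl}, the cuts and the translation lengths that appear are values of integer affine forms, with coefficients bounded in terms of the length of $w$. Which forms appear is decided by comparing such values.
\end{proof}

Let $G<\IET$ have a finite symmetric generating set $\calS$. We give each orbit the metric of its Schreier graph. Since translations commute, there is an integer $M$ such that
\begin{equation}\label{eq_growth}
\text{every ball of radius $r$ in an orbit has at most $(2r+1)^M$ points}
\end{equation}
(see \cite[Lemma 6.2]{DFG1}). We also use two known theorems.

\begin{thm}[Imanishi, see {\cite[\S2.1]{DFG2}}]\label{thm_imanishi}
If $G<\IET$ is finitely generated, then $[0,1)$ is a finite disjoint union of invariant subdomains, on each of which $G$ acts either minimally or through a finite group.
\end{thm}

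\begin{thm}[{\cite[\S\S4--5]{JMMS}}]\label{thm_recurrent}
If $G<\IET$ is finitely generated and the Schreier graph of every orbit is recurrent, then $G$ is amenable.
\end{thm}

Indeed, recurrent actions are extensively amenable \cite{JNS,JMMS}, and a subgroup of $\IET$ whose action on the interval is extensively amenable is amenable \cite{JMMS}.

\subsection{Free groups and commutators}

We write $[g,h]=g\m h\m gh$. We use the following properties of a free group $F$, see \cite[Chapter I]{LS}. Two elements that do not commute are a basis of a free subgroup. The centralizer of $u\neq1$ is cyclic, so commutation is transitive on $F\setminus\{1\}$. If $g\m ug$ commutes with $u\neq 1$, then so does $g$. Two non-trivial normal subgroups have non-trivial intersection.

By the last property, if $F$ acts faithfully on a finite union of invariant sets, then it acts faithfully on one of them. With Theorem \ref{thm_imanishi}, this gives:

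\begin{lem}\label{lem_component}
A finitely generated free subgroup of $\IET$ acts faithfully and minimally on some invariant subdomain.\qed
\end{lem}

\begin{lem}\label{lem_comm}
Let $g,h$ be bijections of a set.
\begin{enumerate}
\item If $g$ fixes $x$ and $hx$, then $[g,h]$ and $[h,g]$ fix $x$.
\item If $D\supset\supp g\cap\supp h$, then $\supp[g,h]\subset D\cup g\m D\cup h\m D$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case, $ghx=hx=hgx$. For the second, take $x$ outside the union. If $h$ moves $x$, then it also moves $hx$, so $g$ fixes both points and the first case applies. The same holds with $g$ and $h$ exchanged. Otherwise $g$ and $h$ both fix $x$.
\end{proof}

\section{Minimal free groups are uniquely ergodic}\label{sec_ue}

In this section, $G<\IET$ is minimal and $\calS$ is a finite symmetric generating set containing $\id$. A \emph{mean} is a finitely additive probability measure on the algebra of subdomains. The next proof is an elementary version of the distinction between homogeneous and non-homogeneous systems of isometries \cite{GLP}.

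\begin{prop}\label{prop_ue}
If $G$ is not amenable, then Lebesgue measure is its only invariant mean.
\end{prop}

\begin{proof}
Let $x\in[0,1)$ and $0<\ell\leq1-x$. Say that an edge from $y$ to $sy$, with $s\in\calS$, is \emph{$\ell$-regular} if $[y,y+\ell)\subset[0,1)$ and $s$ is a translation on this interval. Let $C_\ell(x)$ be the set of points joined to $x$ by $\ell$-regular edges. For each $y\in C_\ell(x)$, some element of $G$ translates $[x,x+\ell)$ onto $[y,y+\ell)$. By right continuity, $C_\ell(x)$ increases to the orbit of $x$ as $\ell$ decreases to $0$.

Call $C_\ell(x)$ \emph{sparse} if its points are at mutual distances at least $\ell/3$ in $\bbR$. In this case it is finite. An edge labelled $s$ that leaves it starts in $(b-\ell,b)$ for some discontinuity $b$ of $s$, so there are at most $3\sum_{s\in\calS}d(s)$ such edges. If $C_\ell(x)$ is sparse for arbitrarily small $\ell$, then the orbit of $x$ is exhausted by finite sets with boundaries of bounded size. It is then recurrent by the Nash-Williams criterion. By Theorem \ref{thm_recurrent}, this cannot happen for all $x$. So we fix $x$ and $\ell_0$ such that $C_\ell(x)$ is sparse for no $\ell\leq\ell_0$.

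Let $\nu$ be an invariant mean, and put $\Phi(t)=\nu([x,x+t))$. For $\ell\leq\ell_0$, there are points $y$ and $y+\theta$ in $C_\ell(x)$ with $0<\theta<\ell/3$. Splitting $[y,y+\theta+t)$ at $y+\theta$ gives
\begin{equation}\label{eq_period}
\Phi(t+\theta)=\Phi(t)+\Phi(\theta)\qquad\text{for }0\leq t\leq\ell-\theta .
\end{equation}
Call $\theta$ a \emph{period on $[0,\ell]$} when \eqref{eq_period} holds. Let $\theta<\ell_0/3$ be a period on $[0,\ell_0]$. Taking $\ell=2\theta$, we get a period $\theta'<2\theta/3$ on $[0,2\theta]$. If $t+\theta'\leq\ell_0$, write $t=k\theta+t_0$ with $0\leq t_0<\theta$. Then
\[
\Phi(t+\theta')=k\Phi(\theta)+\Phi(t_0+\theta')=k\Phi(\theta)+\Phi(t_0)+\Phi(\theta')=\Phi(t)+\Phi(\theta').
\]
So $\theta'$ is a period on $[0,\ell_0]$. Hence $\Phi$ has arbitrarily small periods on $[0,\ell_0]$. Being monotone, it is linear there, with some slope $c$.

Now put $\Psi(z)=\nu([0,z))$. Every orbit meets $[x,x+\ell_0)$, so $\Psi$ is affine with slope $c$ on a right neighbourhood of each point of $[0,1)$. We check that $\Psi$ is left continuous. The group acts on $(0,1]$ by left limits, and the left jump of $\Psi$ is constant along each orbit of this action. A non-zero jump would thus give a finite orbit $O$. Then $O-\eta$ would be a finite invariant subset of $[0,1)$ for small $\eta>0$, contradicting minimality. So $\Psi$ is continuous, with right derivative $c$ everywhere. Since $\Psi(0)=0$ and $\Psi(1)=1$, we get $\Psi(z)=z$.
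\end{proof}

We will use this through the following uniform statement.

\begin{cor}\label{cor_average}
Assume that $G$ is not amenable. Let $A$ be a subdomain and $p>|A|$. There is a finitely supported probability measure $\mu$ on $G$ such that
\[
\mu\{g\mid gy\in A\}\leq p\qquad\text{for every }y\in[0,1).
\]
\end{cor}

\begin{proof}
We use the standard entropy argument. Let $\pi_j$ be the law of $s_j\cdots s_1y$, where the $s_i$ are independent and uniform in $\calS$. Then $\pi_{j+1}$ is the average of the measures $s\pi_j$. Writing $H$ for entropy and $D_{\mathrm{KL}}$ for relative entropy, Pinsker's inequality gives
\[
H(\pi_{j+1})-H(\pi_j)=\frac1{\#\calS}\sum_{s\in\calS}D_{\mathrm{KL}}(s\pi_j\,\|\,\pi_{j+1})\geq\frac1{2\#\calS}\sum_{s\in\calS}\|s\pi_j-\pi_{j+1}\|_1^2 .
\]
As $\id\in\calS$, we get $\|s\pi_j-\pi_j\|_1^2\leq4\#\calS\,(H(\pi_{j+1})-H(\pi_j))$. By \eqref{eq_growth}, $H(\pi_n)\leq M\log(2n+1)$. So $\nu_{n,y}=\frac1n\sum_{j<n}\pi_j$ satisfies
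\[
\|s\nu_{n,y}-\nu_{n,y}\|_1^2\leq\frac{4M\#\calS\log(2n+1)}n
\]
for all $y$ and all $s\in\calS$. If for each $n$ there were $y_n$ with $\nu_{n,y_n}(A)>p$, a cluster point of these measures would be an invariant mean giving $A$ a mass at least $p$. This contradicts Proposition \ref{prop_ue}. So for some $n$, the average of the laws of $s_j\cdots s_1$ over $j<n$ is a suitable $\mu$.
\end{proof}

\section{Free groups are discrete}\label{sec_discrete}

\subsection{Supports are large}

\begin{thm}\label{thm_half}
Let $F<\IET$ be a finitely generated minimal free group. Then $|\supp u|\geq1/2$ for all $u\in F\setminus\{1\}$.
\end{thm}

Let $\kappa$ be the infimum of $|\supp u|$ over $F\setminus\{1\}$. The theorem follows from the next two lemmas.

\begin{lem}\label{lem_positive}
One has $\kappa>0$.
\end{lem}

\begin{proof}
Fix a finite symmetric generating set $\calS$, take $M$ as in \eqref{eq_growth}, and choose $p>0$ with $3p\,2^M<1$. Assume that some $u\neq1$ has $|\supp u|<p/2$. Let $u'$ be a conjugate of $u$ that does not commute with $u$, and let $A=\supp u\cup\supp u'$. Take $\mu$ from Corollary \ref{cor_average} for $A$ and $p$. Let $L$ bound the word lengths of $u$, $g\m ug$ and $g\m u'g$ for all $g$ in the support of $\mu$.

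Let $\Sigma$ consist of $0$ and the discontinuity points of the elements of $\calS$. Let $\Sigma(r)$ be its $r$-neighbourhood in the Schreier graphs, and put
\[
N(w,r)=\#\big(\supp w\cap\Sigma(r)\big).
\]
If $w\neq1$ has length at most $r$, then $N(w,r)\geq1$. Indeed, the least point of $\supp w$ is $0$ or a discontinuity of $w$, and these points lie in $\Sigma(r)$.

\emph{Claim.} Let $w\neq1$ have length at most $\rho$, where $\rho\geq L$, and let $r\geq0$. Then there is $w'\neq1$, of length at most $2\rho+2L$, such that $N(w',r)\leq3p\,N(w,r+\rho)$.

By averaging over $\mu$, we find $g$ in the support of $\mu$ that sends at most $p\,N(w,r+\rho)$ points of $\supp w\cap\Sigma(r+\rho)$ into $A$. One of $g\m ug$ and $g\m u'g$ does not commute with $w$. Call it $v$, and put $w'=[w,v]$. By Lemma \ref{lem_comm}, each point of $\supp w'\cap\Sigma(r)$ is of the form $z$, $w\m z$ or $v\m z$, with $z\in\supp w\cap g\m A$. Since $w$ and $v$ have length at most $\rho$, this point $z$ lies in $\Sigma(r+\rho)$. The claim follows.

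Put $\rho_j=(3\cdot2^j-2)L$, so that $\rho_0=L$ and $\rho_{j+1}=2\rho_j+2L$. Fix $J$, and put $r_j=\rho_j+\dots+\rho_J$. Starting from $w_0=u$, the claim gives non-trivial elements $w_1,\dots,w_J$, with $w_j$ of length at most $\rho_j$, such that $N(w_{j+1},r_{j+1})\leq3p\,N(w_j,r_j)$. Since $r_J=\rho_J$ and $2r_0+1\leq13L\,2^J$, we get
\[
1\leq N(w_J,r_J)\leq(3p)^J\,\#\Sigma(r_0)\leq\#\Sigma\cdot(13L)^M(3p\,2^M)^J .
\]
This fails for large $J$.
\end{proof}

\begin{lem}
If $\kappa<1/2$, then $\kappa=0$.
\end{lem}

\begin{proof}
Let $u\neq1$ have support $A$, of measure $a<1/2$, and let $0<\eps<1/4$. Take $\mu$ from Corollary \ref{cor_average} for $A$ and $p=a+\eps$. The centralizer $Z$ of $u$ has infinite index. So there is $h\in F$ such that $gh\notin Z$ for all $g$ in the support of $\mu$. Integrating the inequality $\mu\{g\mid ghy\in A\}\leq a+\eps$ over $y\in A$, we find $k=gh\notin Z$ such that $D=A\cap k\m A$ has measure $t\leq a(a+\eps)$.

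The element $v=k\m uk$ has support $k\m A$ and does not commute with $u$. Apply Khintchine's recurrence theorem to $u$ on $A$ and to $v$ on $k\m A$. It gives $i,j\geq1$ such that $|D\cap u^{-i}D|$ and $|D\cap v^{-j}D|$ are both at least $t^2/a-\eps$. The commutator $[u^i,v^j]$ is non-trivial, so by Lemma \ref{lem_comm},
\[
\kappa\leq|D\cup u^{-i}D\cup v^{-j}D|\leq3t-2t^2/a+2\eps .
\]
The right side increases with $t$ on $[0,3a/4]$. Letting $\eps\to0$, we get $\kappa\leq3a^2-2a^3$. Letting $a\to\kappa$, we get $\kappa(1-\kappa)(1-2\kappa)\leq0$, so $\kappa=0$.
\end{proof}

\subsection{Convergence in measure}

The next proof combines elements that are trivial on different pieces of the space. A similar step occurs in Nekrashevych's study of free groups acting on rooted trees \cite{Nek}.

\begin{thm}\label{thm_discrete}
Every finitely generated free subgroup $F<\IET$ is discrete for the topology of convergence in measure.
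\end{thm}

\begin{proof}
By Lemma \ref{lem_component}, we may assume that $F$ is minimal. Say that a sequence $(g_n)$ \emph{spares} a set $E$ if $|E\cap\supp g_n|\to0$. We first note:
\begin{quote}
$(*)$\quad If $(g_n)$ spares $E$ and $h_n\to\id$, then $[g_n,h_n]$ and $[h_n,g_n]$ spare $E$.
\end{quote}
Indeed, by Lemma \ref{lem_comm}, a point of $E$ moved by one of these commutators lies in $E\cap\supp g_n$, in $E\setminus h_n\m E$, or in $h_n\m(E\cap\supp g_n)$.

A coset of a cyclic subgroup of $F$ has $O(n)$ elements of length at most $n$. So by \eqref{eq_growth}, the stabilizer of $0$ is neither trivial nor cyclic. It contains two non-commuting elements $t,t'$, and they fix pointwise some interval $I=[0,\eta)$.

Assume that $F$ is not discrete. Call a subdomain \emph{good} if it is spared by some sequence of non-trivial elements of $F$ tending to $\id$. The empty set is good. We claim that if $A$ is good and $g\in F$, then $A\cup gI$ is good.

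Let $v_n\to\id$ be non-trivial elements sparing $A$. Choose $t_n\in\{gtg\m,gt'g\m\}$ not commuting with $v_n$, and put
\[
w_n=[t_n,v_n],\qquad v'_n=[w_n,v_n].
\]
Both sequences tend to $\id$, because $t_n$ takes at most two values. If $v'_n$ were trivial, then $t_n\m v_n\m t_n=w_nv_n\m$ would commute with $v_n$, hence so would $t_n$. Thus $v'_n\neq1$. Since $t_n$ fixes $gI$ pointwise, $(*)$ shows that $(w_n)$ spares $gI$, and then that $(v'_n)$ spares $gI$. Since $(v_n)$ spares $A$ and $w_n\to\id$, it also shows that $(v'_n)$ spares $A$. This proves the claim.

By minimality, the sets $gI$ cover $[0,1)$. So some good subdomain has measure greater than $1/2$, which contradicts Theorem \ref{thm_half}.
\end{proof}

A non-trivial element of a free group has infinite order and lies in a free subgroup of rank $2$. Hence:

\begin{cor}
No rigid transformation $T\neq\id$ belongs to a free subgroup of $\IET$.\qed
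\end{cor}

Veech \cite{Vee2} proved that almost every irreducible transformation is rigid, so almost none lies in a free group. To bound the dimension we need more, and we will use that the constant $1/2$ does not depend on the group.

\section{Almost no transformation lies in a free group}\label{sec_dim}

\subsection{A criterion}

\begin{lem}\label{lem_criterion}
Let $T\in\IET$ be minimal. Assume that there are integers $q_k\geq1$ and reals $\theta_k\to0$ such that $E_k=\{x\mid T^{q_k}x=x+\theta_k\}$ has measure at least $4/5$. Then $T$ belongs to no free subgroup of $\IET$.
\end{lem}

\begin{proof}
Otherwise, $T$ and some $S$ are a basis of a free group, which is minimal. Let $x\in E_k\cap S\m E_k$ be at distance more than $|\theta_k|$ from the discontinuities of $S$. Then
\[
ST^{q_k}x=S(x+\theta_k)=Sx+\theta_k=T^{q_k}Sx .
\]
So the non-trivial element $[S,T^{q_k}]$ has support of measure at most $2/5+2d(S)|\theta_k|$. For large $k$, this contradicts Theorem \ref{thm_half}.
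\end{proof}

\subsection{Rauzy--Veech induction}

Fix an irreducible permutation $\sigma$ of $n\geq2$ letters. Call $\lambda\in\Delta$ \emph{irrational} if its coordinates are linearly independent over $\bbQ$. Normalize the volume so that $\vol\Delta=1$. We recall some standard facts, for which we refer to \cite{Via}.

For irrational $\lambda$, the map $T_\lambda$ is minimal. The induction assigns to it an infinite path, starting at $\sigma$, in a finite directed graph whose vertices are irreducible permutations. Each finite path $\gamma$ has a non-negative matrix $B_\gamma\in GL_n(\bbZ)$, and $B_{\gamma\gamma'}=B_\gamma B_{\gamma'}$. The path of $\lambda$ begins with $\gamma$ exactly when $\lambda$ lies in the simplex $\Delta_\gamma=\Delta\cap B_\gamma\bbR_{>0}^n$.

In that case, put $\lambda'=B_\gamma\m\lambda$. The first return map of $T_\lambda$ to $[0,\sum\lambda'_i)$ exchanges $n$ intervals $J_i$ of lengths $\lambda'_i$. The return time of $J_i$ is the sum $h_i(\gamma)$ of the $i$-th column of $B_\gamma$. The sets $T_\lambda^jJ_i$, for $0\leq j<h_i(\gamma)$, partition $[0,1)$, and $T_\lambda$ is a translation on each of them. Along the path of $\lambda$, the length $\sum\lambda'_i$ tends to $0$.

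The number $H(\gamma)=\max_ih_i(\gamma)$ is non-decreasing along a path, tends to infinity, and at most doubles at each step. Moreover,
\begin{equation}\label{eq_volume}
\vol\Delta_\gamma=\prod_ih_i(\gamma)\m,\qquad h_i(\gamma\gamma')\leq H(\gamma)\,h_i(\gamma').
\end{equation}
By the theorem of Masur and Veech \cite{Mas,Vee1}, for almost every $\lambda$, the simplices $\Delta_\gamma$ along the path of $\lambda$ shrink to $\lambda$. Finally, say that $\gamma$ is \emph{$K$-balanced} if $H(\gamma)\leq K\min_ih_i(\gamma)$.

\begin{lem}[Kerckhoff {\cite[Corollary 1.7]{Ker}}, see also {\cite[Theorem A.2]{AGY}}]\label{lem_kerckhoff}
There are $K>1$ and $p>0$, depending only on $n$, with the following property. For each finite path $\gamma$, a proportion at least $p$ of $\Delta_\gamma$ is covered by the simplices $\Delta_{\gamma_1}$, where $\gamma_1$ is a $K$-balanced extension of $\gamma$ with $H(\gamma_1)\leq KH(\gamma)$.
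\end{lem}

The passage from measure to dimension in the next proof is of the kind used by Avila and Delecroix \cite{AD}.

\begin{thm}\label{thm_single}
For each $n\geq2$ there is $\delta\in(0,1)$ such that, for every irreducible permutation $\sigma$ of $n$ letters, the set of $T\in\IET_\sigma$ that belong to a free subgroup of $\IET$ has Hausdorff dimension at most $n-1-\delta$.
\end{thm}

\begin{proof}
Let $\lambda$ be irrational. Call an initial segment $\gamma$ of its path a \emph{rigid time} for $\lambda$ if $\lambda'=B_\gamma\m\lambda$ satisfies
\[
h_1(\gamma)\Big(\lambda'_1-\sum_{i>1}\lambda'_i\Big)\geq\frac45 .
\]
Put $h=h_1(\gamma)$. The return map $T_\lambda^h$ translates $J_1$ by some $\theta$ with $|\theta|\leq\sum_{i>1}\lambda'_i$. If $y$ and $y+\theta$ are in $J_1$ and $0\leq j<h$, then $T_\lambda^h(T_\lambda^jy)=T_\lambda^j(y+\theta)=T_\lambda^jy+\theta$. So at a rigid time, $T_\lambda^h$ is the translation by $\theta$ on a set of measure at least $4/5$. By Lemma \ref{lem_criterion}, if $\lambda$ has infinitely many rigid times, then $T_\lambda$ is in no free subgroup.

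Let $E(\gamma)$ be the set of irrational $\lambda\in\Delta_\gamma$ having no rigid time that extends or equals $\gamma$. The set in the theorem is covered by countably many hyperplanes and by the countably many sets $E(\gamma)$. It remains to bound the dimension of $E(\gamma)$.

For each vertex $\rho$ of the graph, the Masur--Veech theorem gives a finite path $\gamma_\rho$ starting at $\rho$ such that $\sum_{i>1}x_i<x_1/(10K)$ for all $x\in\Delta_{\gamma_\rho}$. Let $\gamma_1$ be a $K$-balanced path ending at $\rho$. Then $\gamma_1$ is a rigid time for every irrational $\lambda\in\Delta_{\gamma_1\gamma_\rho}$. Indeed, with $h_i=h_i(\gamma_1)$ and $\lambda'=B_{\gamma_1}\m\lambda$, we have $1=\sum h_i\lambda'_i\leq\frac{11}{10}h_1\lambda'_1$, so that
\[
h_1\Big(\lambda'_1-\sum_{i>1}\lambda'_i\Big)\geq\frac9{10}h_1\lambda'_1\geq\frac9{11}>\frac45 .
\]
Also, \eqref{eq_volume} gives $\vol\Delta_{\gamma_1\gamma_\rho}\geq K^{-n}\vol\Delta_{\gamma_\rho}\vol\Delta_{\gamma_1}$. Apply this to the minimal paths $\gamma_1$ in Lemma \ref{lem_kerckhoff}, whose simplices are disjoint. We obtain $K_1>1$ and $p_1\in(0,1)$, depending only on $n$, with the following property. For each $\gamma$, a proportion at least $p_1$ of $\Delta_\gamma$ is covered by simplices $\Delta_{\gamma'}$ that miss $E(\gamma)$, where $\gamma'$ extends $\gamma$ and $H(\gamma')\leq K_1H(\gamma)$.

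Consider the minimal extensions $\gamma^+$ of $\gamma$ such that $H(\gamma^+)>K_1H(\gamma)$. They satisfy $H(\gamma^+)\leq2K_1H(\gamma)$, and their simplices partition the irrational points of $\Delta_\gamma$. Each $\Delta_{\gamma^+}$ is contained in one of the above $\Delta_{\gamma'}$, or is disjoint from all of them. So those that meet $E(\gamma)$ fill a proportion at most $1-p_1$ of $\Delta_\gamma$. Moreover, $E(\gamma)\cap\Delta_{\gamma^+}\subset E(\gamma^+)$.

Repeat this $j$ times, and put $H_j=(2K_1)^jH(\gamma)$. We cover $E(\gamma)$ by disjoint simplices of total volume at most $(1-p_1)^j$. Each has volume at least $H_j^{-n}$ by \eqref{eq_volume}, so there are at most $H_j^n$ of them. For $r\leq1$, passing to the $r$-neighbourhood increases the volume of a convex subset of $\Delta$ by at most $c_nr$, with $c_n$ depending only on $n$. So for $r_j=H_j^{-n-1}$, the $r_j$-neighbourhood of $E(\gamma)$ has volume at most
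\[
(1-p_1)^j+c_nH_j\m=O(r_j^\delta),\qquad\text{where }\delta=\frac1{n+1}\min\Big\{1,\frac{-\log(1-p_1)}{\log(2K_1)}\Big\}.
\]
Since $(r_j)$ is a geometric sequence, $E(\gamma)$ has upper box dimension at most $n-1-\delta$.
\end{proof}

\subsection{Pairs with arbitrary permutations}

\begin{cor}\label{cor_pairs}
For any permutations $\sigma,\tau$, there is an open set $\Omega\subset\IET_\sigma\times\IET_\tau$ whose complement has positive Hausdorff codimension, and such that no pair in $\Omega$ generates a free group.
\end{cor}

\begin{proof}
We follow the reduction of \cite[\S3]{Gou}. Let $(S,T)$ have break points $a_1<\dots<a_{n-1}$ and $b_1<\dots<b_{m-1}$. Call the pair \emph{regular} if $1$, the $a_i$ and the $b_j$ are linearly independent over $\bbQ$. The other pairs lie in countably many hyperplanes. By Lemma \ref{lem_signs}, a relation satisfied by a regular pair holds in a neighbourhood. So it suffices to bound the dimension of the set of regular free pairs, and we may do so locally.

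Let $(S,T)$ be regular, and put $\Lambda=\bbZ+\sum\bbZ b_j$. Cut $[0,1)$ at the points $b_j$ and $T\m a_i$. Since $T\m a_i\in a_i+\Lambda$, these points are distinct, and they are affine coordinates on a neighbourhood of $(S,T)$. On a small neighbourhood, $R=ST$ exchanges the resulting intervals according to a constant permutation.

We claim that if $t$ is one of these cuts and $R$ preserves $[0,t)$, then so do $S$ and $T$. Put $W=T[0,t)=S\m[0,t)$, and consider the boundary points of $W$ in $(0,1)$. By the first description, they lie in $\Lambda\cup\{Tt\}$. By the second, they lie in $\{a_1,\dots,a_{n-1},S\m t\}$. No $a_i$ is in $\Lambda$.

If $t=b_j$, then $Tt\in\Lambda$, so the only boundary point is $S\m t$.

If $t=T\m a_i$, write $S\m t=t-\theta$, where $\theta$ is a translation length of $S$. Expand $a_i-\theta$ in the lengths $\lambda_1,\dots,\lambda_n$ of the intervals of $S$. By \eqref{eq_transl}, the coefficient of $\lambda_1$ is at least $1$, and that of $\lambda_n$ is at most $0$. Hence $a_i-\theta\notin\bbZ$, and by regularity $S\m t\notin\Lambda$. So the only boundary point is $a_i=Tt$.

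In both cases, the subdomain $W$ has a single boundary point in $(0,1)$, and this point is not in $W$. So $W$ is an initial interval. Having measure $t$, it equals $[0,t)$. The claim follows.

Thus the intervals that correspond to the irreducible blocks of the permutation of $R$ are invariant under $S$ and $T$. If $\langle S,T\rangle$ is free, it acts faithfully on one of them. On that block, $R$ is non-trivial, so the block has at least two letters, and the restriction of $R$ belongs to a free group. The normalized lengths of this block then lie in the exceptional set of Theorem \ref{thm_single}. These normalized lengths are part of a smooth system of local coordinates, so this condition has positive codimension.
\end{proof}

\section{Free families have many discontinuities}\label{sec_kraft}

In this section, we work on any \emph{domain} $\calD$, meaning a finite disjoint union of circles and intervals $[a,b)$, as in \cite{DFG1}. The number $d(s)$ counts discontinuities for the topology of $\calD$. Cutting $\calD$ into intervals identifies $\IET(\calD)$ with $\IET$, so Lemma \ref{lem_component} and Theorem \ref{thm_half} apply.

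\begin{thm}\label{thm_kraft}
If $s_1,\dots,s_k\in\IET(\calD)$ are a basis of a free group, then
\[
\sum_{i=1}^k2^{-d(s_i)}\leq1 .
\]
In particular, any $2^d+1$ transformations with at most $d$ discontinuities each satisfy a non-trivial relation.
\end{thm}

The idea is to throw many short arcs at random, and to move them by the generators that cut none of them. If there are enough such moves, then some reduced word brings all the arcs back.

\begin{proof}
Let $Y$ be an invariant subdomain on which the group is faithful and minimal. Rescale so that $|Y|=1$. Assume that the inequality fails, and choose $c>\log2$ such that $\sum_ie^{-c\,d(s_i)}>1$.

Let $N$ be large and $\ell=c/N$. Let $Y_\ell$ be the set of points $y$ such that the arc $[y,y+\ell)$ exists and is contained in $Y$. Then $|Y_\ell|\to1$ as $N\to\infty$. Let $\mathbb P$ be the uniform probability measure on $Y_\ell^N$. For $\omega=(y_1,\dots,y_N)$, put $U(\omega)=\bigcup_j[y_j,y_j+\ell)$.

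A point of $Y$ at distance more than $\ell$ from the endpoints of $Y$ is outside $U(\omega)$ with probability $(1-\ell/|Y_\ell|)^N$. So the expectation of $|U(\omega)|$ tends to $1-e^{-c}>1/2$. Changing one coordinate changes $|U(\omega)|$ by at most $\ell$, so its variance is at most $N\ell^2$ by the Efron--Stein inequality. Hence the probability of
\[
X=\{\omega\in Y_\ell^N\mid |U(\omega)|>1/2\}
\]
tends to $1$. Let $X_i$ be the set of $\omega\in X$ such that $s_i$ is continuous on each of the $N$ arcs. Then
\[
\mathbb P(X_i)\geq\big(1-d(s_i)\ell/|Y_\ell|\big)^N-(1-\mathbb P(X)),
\]
and the right side tends to $e^{-c\,d(s_i)}$. We fix $N$ such that $\sum_i\mathbb P(X_i)>1$.

For $\omega\in X_i$, the tuple $s_i\omega=(s_iy_1,\dots,s_iy_N)$ satisfies $U(s_i\omega)=s_iU(\omega)$, so it lies in $X$. Form a graph with vertex set $X$, having an edge labelled $s_i$ from each $\omega\in X_i$ to $s_i\omega$. At each vertex, a given label occurs on at most one outgoing edge and at most one incoming edge. A cycle through $\omega$, possibly of length $1$ or $2$, would thus spell a non-trivial reduced word that fixes $U(\omega)$ pointwise. This is impossible by Theorem \ref{thm_half}. So the graph is a forest.

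We conclude with a counting argument from the theory of cost \cite{Lev}. View $Y$ as a subset of $\bbR$ by cutting the circles. The vectors $s_i\omega-\omega$ lie in a finite set $V\subset\bbR^N$. Put $X_{i,v}=\{\omega\in X_i\mid s_i\omega=\omega+v\}$. Let $B$ be a finite subset of the abelian group generated by $V$. For every $\xi\in\bbR^N$, the forest induced on $(\xi+B)\cap X$ has no more edges than vertices. Integrating over $\xi$, we get
\[
\sum_i\sum_{v\in V}\#\big(B\cap(B-v)\big)\,\mathbb P(X_{i,v})\leq\#B\cdot\mathbb P(X).
\]
Divide by $\#B$, and let $B$ run through a F\o lner sequence. This gives $\sum_i\mathbb P(X_i)\leq1$, a contradiction.
\end{proof}

\begin{rem}
The case $d(s_1)=0$ gives back the theorem of \cite{DFG1} on virtual multi-rotations.

The bound $2^d$ cannot be made subexponential without answering Katok's question. Indeed, if $x,y,z$ are a basis of a free subgroup, then so are the $2^n$ elements $wzw\m$, where $w$ is a positive word of length $n$ in $x$ and $y$. These have $O(n)$ discontinuities each.
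\end{rem}

\section{Generic subgroups contain no free group}\label{sec_nofree}

\subsection{Well approximable discontinuities}

\begin{thm}\label{thm_dioph}
Let $G<\IET$ be generated by finitely many maps, with discontinuity points $\alpha_1,\dots,\alpha_r$. If
\[
\liminf_{q\to\infty}\sqrt q\,\max_i\|q\alpha_i\|=0,
\]
then $G$ has no free subgroup.
\end{thm}

\begin{proof}
Assume that $a,b\in G$ are a basis of a free group $F$, and put $\calS=\{a^{\pm1},b^{\pm1}\}$. We show that $F$ is not discrete, contrary to Theorem \ref{thm_discrete}.

The discontinuity points and the translation lengths of the elements of $\calS$ form a finite subset of $\bbZ+\sum\bbZ\alpha_i$. Let $\eta=\eta(q)$ be the maximum of $\|q\beta\|$ over the points $\beta$ of this set. Then $\liminf q\eta^2=0$. Fix $0<\eps<1/4$, an integer $K\geq1/\eps$, and an even integer $A>0$ such that $(2/\sqrt3)^A>2K$. Choose $q>1/\eps$ such that $n=Aq$ satisfies $n\eta^2\leq\eps^3$. In particular, $\eta\leq\eps/4$.

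Call \emph{cells} the $q$ intervals $[i/q,(i+1)/q)$, and put $Z=\{x\mid\|qx\|\leq\eta\}$. For each cell $J$ and each $s\in\calS$, the map $s$ is a translation on $J\setminus Z$, and sends this set into a single cell. So for a sequence $s_1,\dots,s_n$ in $\calS$, the cell of $x$ determines the cell of $s_n\cdots s_1x$, provided that the trajectory $x,s_1x,\dots,s_n\cdots s_1x$ avoids $Z$.

Most trajectories do avoid $Z$. To see this, define operators on $L^2([0,1))$ by $Pf=\frac14\sum_{s\in\calS}f\circ s$ and $Q=1_{Z^c}P1_{Z^c}$. They are self-adjoint and preserve positivity. The function
\[
\varphi(x)=\min\big\{1,\ \eps\m\max\{0,\|qx\|-\eta\}\big\}
\]
vanishes on $Z$. It satisfies $\langle\varphi,\varphi\rangle\geq1-2(\eta+\eps)$, and $|\varphi\circ s-\varphi|\leq\eta/\eps$ for $s\in\calS$. Therefore $\langle Q\varphi,\varphi\rangle=\langle P\varphi,\varphi\rangle\geq\langle\varphi,\varphi\rangle-\eta^2/(2\eps^2)$. For independent uniform $x,s_1,\dots,s_n$, the probability of avoiding $Z$ is $\langle Q^n1,1\rangle$. Since $n$ is even, Jensen's inequality for the spectral measure of $\varphi$ gives
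\[
\langle Q^n1,1\rangle\geq\langle Q^n\varphi,\varphi\rangle\geq\langle\varphi,\varphi\rangle\Big(\frac{\langle Q\varphi,\varphi\rangle}{\langle\varphi,\varphi\rangle}\Big)^n\geq\langle\varphi,\varphi\rangle-\frac{n\eta^2}{2\eps^2}\geq1-3\eps .
\]
So for at least half of the $4^n$ sequences, the trajectory of $x$ avoids $Z$ for all $x$ outside a set of measure at most $6\eps$.

By Kesten's theorem \cite{Kes}, an element of $F$ is the product of at most a proportion $(\sqrt3/2)^n$ of all sequences. Hence these sequences represent at least $\frac12(2/\sqrt3)^n>K^q$ distinct elements $g$. For each such $g$, there is a map $\bar g$ from cells to cells such that $gx\in\bar g(J)$ for $x\in J$, apart from a set of points $x$ of total measure at most $6\eps$.

Cut $[0,1)$ into $K$ equal parts. For each cell $J$, record which part contains the left endpoint of $\bar g(J)$. There are at most $K^q$ records, so two elements $g\neq g'$ have the same one. Then $|gx-g'x|\leq1/K+1/q\leq2\eps$ outside a set of measure at most $12\eps$. Since $\eps$ is arbitrary, we obtain non-trivial elements $g'g\m$ that tend to $\id$ in measure.
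\end{proof}

\begin{rem}
The hypothesis holds on a dense $G_\delta$ subset of every rational affine subspace of $\bbR^r$. For $r\geq2$, it holds on a subset of $\bbR^r$ of Hausdorff dimension $2(r+1)/3$, by Jarn\'ik's theorem \cite{Jar}. For $r\geq3$ this set has measure zero, and we do not know whether almost every finitely generated subgroup is without free subgroups.
\end{rem}

\subsection{Amenability}

\begin{thm}\label{thm_amenable}
For any permutations $\sigma_1,\dots,\sigma_k$, the tuples that generate an amenable group form a comeagre subset of $\IET_{\sigma_1}\times\dots\times\IET_{\sigma_k}$.
\end{thm}

As in \cite{DFG1}, we perturb rational transformations, but we give each parameter its own scale. Let $r$ be the total number of break points. Order $\bbQ[t]$ by the sign of the lowest non-zero coefficient, so that $t$ is a positive infinitesimal. Put $\Lambda_j=\bbQ t^j+\dots+\bbQ t^r$ for $0\leq j\leq r$, and $\Lambda_{r+1}=0$. Each $\Lambda_{j+1}$ is convex in $\Lambda_j$. An interval exchange of $[0,L)\subset\Lambda_j$ is a bijection made of finitely many translations of intervals $[x,y)\subset\Lambda_j$.

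\begin{lem}\label{lem_lex}
For all $j$ and all $L\geq0$ in $\Lambda_j$, the group of interval exchanges of $[0,L)\subset\Lambda_j$ is amenable.
\end{lem}

\begin{proof}
We use descending induction on $j$, the case $j=r+1$ being trivial. Let $c:\Lambda_j\to\bbQ$ be the coefficient of $t^j$. We may assume $c(L)>0$, since otherwise $[0,L)\subset\Lambda_{j+1}$. It suffices to treat a finitely generated subgroup $G$. Choose $q$ such that $c$ sends $L$, and all break points and translation lengths of the generators, into $\frac1q\bbZ$.

The sets $C_i=\{x\mid i/q<c(x)<(i+1)/q\}$, for $0\leq i<q\,c(L)$, are permuted by $G$, which acts on each of them by translations. Let $G_1$ be the finite index subgroup that preserves each $C_i$. Then $G_2=[G_1,G_1]$ fixes each $C_i$ pointwise.

An interval that meets no $C_i$ has length in $\Lambda_{j+1}$. So a finitely generated subgroup of $G_2$ is supported on finitely many intervals with lengths in $\Lambda_{j+1}$. Putting them end to end embeds this subgroup in a group of interval exchanges over $\Lambda_{j+1}$. By induction $G_2$ is amenable, and hence so is $G$.
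\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_amenable}]
Parametrize tuples by their break points $\alpha\in\bbR^r$. Let $O_n$ be the interior of the set of $\alpha$ whose group has a $\frac1n$-F\o lner set for the given generators. By Baire's theorem, it suffices to show that each $O_n$ is dense.

Let $\alpha^0$ be a rational parameter, and put $\alpha(t)=\alpha^0+(t,t^2,\dots,t^r)$. These break points define interval exchanges of $[0,1)\subset\Lambda_0$. By Lemma \ref{lem_lex}, the group they generate has a $\frac1n$-F\o lner set. The F\o lner property of this set only depends on which words, in a certain finite list, are trivial.

The proof of Lemma \ref{lem_signs} applies to $\Lambda_0$ as it does to $\bbR$, with the same forms. So triviality of these words only depends on the signs of finitely many non-zero integer affine forms $f$. Each $f(\alpha(t))$ is a non-zero polynomial. Its sign in $\Lambda_0$ is the sign of its value at all small real $t>0$, and hence also the sign of $f$ near such a point $\alpha(t)$. Therefore $\alpha(t)\in O_n$ for all small $t>0$, and $\alpha^0$ lies in the closure of $O_n$.
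\end{proof}

\end{document}
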